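# The cohomological dimension of the $p$-class tower group for almost all cyclic fields of degree $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For 100% of quadratic fields, real or imaginary, we prove that the Galois group of the 2-class field tower has cohomological dimension exactly 3. We also determine the orders of all its Zassenhaus quotients. For every odd prime $p$, we prove that the $p$-class tower group has cohomological dimension 2 for 100% of cyclic fields of degree $p$. In both cases the full ring of integers is a $K(\pi,1)$ for $p$. The proofs are unconditional and use no machine computation.

## 1. Introduction

Fix a prime $p$. For a number field $K$, let $K^\infty$ be the maximal pro-$p$ extension of $K$ unramified at all places, finite and infinite. Put $G_K=\mathrm{Gal}(K^\infty/K)$. Golod and Shafarevich showed in 1964 that $G_K$ can be infinite. Computing its cohomological dimension in that case is an open problem recorded by Hajir, Maire and Ramakrishna [HMR, §3.4].

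### Previous results

- Labute [L] and Schmidt [S] obtained groups of cohomological dimension 2 by allowing tame ramification at a suitable *nonempty* set of primes. Feuerpfeil, Hamza and Lim [FHL] refined this. Working with odd $p$, they note that no tame group of finite cohomological dimension greater than 2 is known.
- Maire [M] showed that, for $p=2$ and $K$ imaginary quadratic, $G_K$ almost never has cohomological dimension 2. This gives no upper bound.
- Vogel [V] recently gave the first fields with $\operatorname{cd}G_K=2$. He proved criteria for this and verified them by computer for 12,451 imaginary quadratic fields, with $p\in\{3,5,7\}$.

To our knowledge, no infinite family with $0<\operatorname{cd}G_K<\infty$ was known for any $p$. No example was known for $p=2$ or $p\ge 11$, and none was known of dimension greater than 2.

### New results

Cohomology has coefficients in $\mathbb F_p$ unless stated otherwise. Write $H^*(\mathcal O_K)$ for the cohomology ring of the Artin–Verdier site of $\operatorname{Spec}\mathcal O_K$. This is ordinary étale cohomology unless $p=2$ and $K$ has a real place [AC, Prop. 2.11].

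Let $d$ be the $p$-rank of $\mathrm{Cl}(K)$ and $\nu$ the number of infinite places. Put $\delta=1$ if $\mu_p\subset K$ and $\delta=0$ otherwise. By Artin–Verdier duality [AC, Cor. 2.15], the groups $H^i(\mathcal O_K)$ have dimensions
$$1,\quad d,\quad d+\nu-1+\delta,\quad \delta,\quad 0,\ 0,\ \dots \tag{1}$$

There is a natural ring homomorphism $\kappa:H^*(G_K)\to H^*(\mathcal O_K)$. By the Hochschild–Serre spectral sequence, it is bijective in degrees $\le1$ and injective in degree 2. We call $K$ **aspherical** if $\kappa$ is an isomorphism. This is the $K(\pi,1)$ property of [S], with no primes removed.

**Theorem A.** *Let $p$ be any prime. Order the cyclic extensions $K/\mathbb Q$ of degree $p$ by absolute discriminant. Outside a set of density zero, $K$ is aspherical and*
$$\operatorname{cd}G_K=\begin{cases}3&\text{if }p=2,\\ 2&\text{if }p\text{ is odd.}\end{cases}$$
*In particular, $G_K$ is torsion-free.*

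Theorem A follows from two explicit criteria. For a quadratic discriminant $D$, consider the following condition.

> **(E)** $D$ has at least three distinct prime factors. For any distinct primes $\ell_1,\ell_2,\ell_3\mid D$ and any signs $e_1,e_2,e_3\in\{\pm1\}$, there is a prime $r\mid D$ with $r\equiv3\pmod 4$ and $\left(\frac{\ell_i}{r}\right)=e_i$ for $i=1,2,3$.

**Theorem B.** *Let $p=2$, and let $K$ be a quadratic field whose discriminant satisfies* (E). *Then $H^*(\mathcal O_K)$ is a Koszul algebra, $K$ is aspherical, and $\operatorname{cd}G_K=3$. If $a_n$ is the dimension of the $n$-th graded piece of the Zassenhaus filtration of $G_K$, then*
$$\prod_{n\ge1}(1+t^n)^{a_n}=\frac1{1-dt+(d+\nu)t^2-t^3}.$$

Now let $p$ be odd. For distinct primes $q,r$, write $q\to r$ if $r\equiv1\pmod p$ and $q$ is not a $p$-th power modulo $r$. A **core** is a set of eight primes $\equiv 1\pmod p$, divided into pairs $Q_i$ ($i\in\mathbb Z/4$), such that for $q\in Q_i$ and $r$ in the set we have $q\to r$ exactly when $r\in Q_{i+1}$.

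**Theorem C.** *Let $p$ be odd and let $K/\mathbb Q$ be cyclic of degree $p$. Suppose the ramified primes can be ordered so that the first eight form a core and each later prime $q$ satisfies $q\to r$ for at least two earlier primes $r$. Then $K$ is aspherical and $\operatorname{cd}G_K=2$.*

Write $h^i=\dim H^i$. Shafarevich's bound says that $h^2(G_L)-h^1(G_L)\le\dim\mathcal O_L^\times/p$. Equality is proved in [HMR] for $p=2$ and almost all imaginary quadratic $L$. We obtain equality throughout the tower.

**Corollary D.** *For $K$ as in Theorem B or C, Shafarevich's bound is an equality for every finite extension $L$ of $K$ inside $K^\infty$.*

*Proof.* The open subgroup $G_L$ has the same cohomological dimension as $G_K$. By (1), its Euler characteristic is $[L:K]\nu(K)=\nu(L)$. Hence $h^2-h^1=\nu(L)-1+h^3$. For odd $p$ we have $h^3=0$, which gives the claim. For $p=2$ we have $h^3\ge1$, and the bound forces equality. ∎

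### Method

The key idea of Ahlqvist and Carlson [AC] is to dualize cup product with a character into an operation on ideals, computed by norms and Hilbert 90. We evaluate this operation on genus characters. Under (E), the resulting ring has a Koszul filtration. A theorem of Positselski and Vishik then shows that it is the whole cohomology ring of $G_K$.

For odd $p$ we construct a resolution when the ramified primes form a core. We then use étale cohomology to add the other ramified primes one at a time. Section 6 shows that both criteria hold with density one.

## 2. A criterion for Koszulity

Let $A=\mathbb F_2\oplus A_1\oplus A_2\oplus A_3$ be a finite-dimensional commutative graded algebra with $\dim A_3=1$. For $x\in A_1$ put $x^\perp=\{w\in A_2:xw=0\}$.

The next lemma uses the Koszul filtrations of [CTV]. Linear forms with zero product are used in a similar way in [CRV] for Gorenstein algebras. Our algebras will not be Gorenstein.

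**Lemma 1.** *Let $P\subset A_1$ be nonempty. Suppose every $x\in P$ satisfies the following two conditions.*

- **(K1)** *The bilinear form $(v,w)\mapsto xvw$ on $A_1$ has rank at least 2.*
- **(K2)** *There are $y_1,\dots,y_m\in P$, with $m\geq 1$, such that $xy_j=0$ for all $j$ and $\sum_jy_jA_1=x^\perp$. Moreover, for each $j\ge2$ there is $i<j$ with $y_iy_jA_1\ne0$.*

*Then $A$ is generated by $A_1$ and is Koszul.*

*Proof.* For each $x\in P$ fix such a sequence, and put $J(x)=(y_1,\dots,y_m)$. The degree 2 part of this ideal is $x^\perp$, which is a hyperplane by (K1). The ideal contains $A_3$, by (K1) for $y_1$. It follows that:

$(*)$ A proper homogeneous ideal $J\supset J(x)$ is generated by $J_1$ if either $J_2=x^\perp$ or $xJ_1A_1\neq0$.

Indeed, in the second case $J_1A_1$ strictly contains $x^\perp$, so it equals $A_2$. In particular, the ideal $A_{>0}$ is generated by $A_1$.

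Let $\mathcal F$ consist of the zero ideal, the ideals $(y_1,\dots,y_j)$ from the chosen sequences, and all ideals generated by linear forms that contain some $J(x)$. We claim that every nonzero $I\in\mathcal F$ can be written as $I=J+(z)$, with $z\in A_1\setminus J$ and with $J$ and $(J:z)$ in $\mathcal F$.

Suppose first that $I=(y_1,\dots,y_j)$, with $j$ minimal. Take $J=(y_1,\dots,y_{j-1})$ and $z=y_j$. Then $(J:z)\supset J(z)$. If $j=1$, then $(J:z)_2=z^\perp$. If $j\ge2$, then $(J:z)$ contains some $y_i$ with $zy_iA_1\neq0$. In both cases $(*)$ applies.

Otherwise $I$ strictly contains some $J(x)$. Let $J$ be generated by a hyperplane of $I_1$ containing $J(x)_1$, and take $z\in I_1\setminus J$. Then $(J:z)\supset J(x)$. Since $\dim A_2/J_2\le1$, the space $(J:z)_1$ has codimension at most 1 in $A_1$. By (K1), $x(J:z)_1A_1\ne0$, so $(*)$ applies again. This proves the claim.

We therefore have exact sequences
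$$0\to (A/(J:z))(-1)\to A/J\to A/I\to0.$$
Induction on $i$, and then on $\dim I_1$, shows that $\mathrm{Tor}^A_i(A/I,\mathbb F_2)$ is concentrated in degree $i$ for all $I\in\mathcal F$. Take $I=A_{>0}$. ∎

## 3. Cup products of genus characters

In §§3–4 we take $p=2$ and $K=\mathbb Q(\sqrt D)$, where the discriminant $D$ satisfies (E). Put $A=H^*(\mathcal O_K)$. Hilbert symbols $(a,c)_\ell$ and Legendre symbols $[c/\ell]$ are written additively, with values in $\mathbb F_2$. Divisors are also written additively, and $\mathbf N$ denotes the absolute norm.

Put
$$V=\{c\in K^\times:\operatorname{div}c\in2\operatorname{Div}K\}/K^{\times2}.$$
We use the following results from [AC, Cor. 2.15, Props. 3.11 and 3.13].

- **(AC1)** $A_1=\mathrm{Hom}(\mathrm{Cl}(K),\mathbb F_2)$, $A_2=V^\vee$ and $A_3=\mathbb F_2$.
- **(AC2)** If $x\in A_1$ corresponds to $K(\sqrt a)$ and $w\in A_2$, then $xw=\langle w,a\rangle$.
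- **(AC3)** Let $0\neq x\in A_1$ correspond to $L/K$, with Galois group $\langle\sigma\rangle$, and let $\operatorname{div}c=2\mathfrak c$. Suppose $N_{L/K}t=c$ and $\mathfrak c\mathcal O_L=I-\sigma I+\operatorname{div}t$. Then $\langle xy,c\rangle=y(N_{L/K}I+\mathfrak c)$ for all $y\in A_1$.

Suppose $D$ has $n$ distinct prime factors. One of them is $3\bmod4$, so genus theory gives $d=n-\nu$. By (1), $\dim V=n$. The squarefree divisors of $D$, of either sign, form a subspace of $\mathbb Q^\times/\mathbb Q^{\times2}$ of dimension $n+1$. This subspace maps to $V$ with kernel $\{1,D\}$. Hence *every element of $V$ is represented by a squarefree divisor of $D$.*

Let $\mathcal D$ be the set of divisors $a$ of $D$ with $a\equiv1\pmod4$ and $1<a<|D|$. For $a\in\mathcal D$, the extension $K(\sqrt a)/K$ is unramified at all places. Let $x_a\in A_1$ be its class.

**Proposition 2.** *Let $a,b\in\mathcal D$, and let $c$ be a squarefree divisor of $D$, of either sign, that is prime to $a$. Then*
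$$\langle x_ax_b,c\rangle=\sum_{\ell\mid b}(a,c)_\ell .$$

*Proof.* Put $a'=D/a$, $F=\mathbb Q(\sqrt a)$, $F'=\mathbb Q(\sqrt{a'})$ and $L=FF'=K(\sqrt a)$.

*Step 1: solving the norm equation.* The quadratic form $N_{F/\mathbb Q}\perp(-c)N_{F'/\mathbb Q}$ is isotropic at every place $v$. If $D$ is not a square in $\mathbb Q_v$, the two local norm groups are distinct subgroups of index at most 2, so they generate $\mathbb Q_v^\times$. If $D$ is a square in $\mathbb Q_v$, then $v=\infty$ or $v\nmid D$, and $c$ is a local norm from $F$.

By Hasse–Minkowski, $c=c_1c_2$ with $c_1=N_{F/\mathbb Q}t_1$ and $c_2=N_{F'/\mathbb Q}t_2$. Put $t=t_1t_2$, so that $N_{L/K}t=c$. The divisor $\mathfrak c\mathcal O_L-\operatorname{div}t$ has norm zero, so it equals $I-\sigma I$ for some $I$.

*Step 2: $v_\ell(\mathbf NI)\equiv v_\ell(c_1)\pmod2$ for every prime $\ell$.* Let $\mathfrak L$ be a prime of $L$ over $\ell$. There are three cases.

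(i) $\mathfrak L$ has residue degree 2. Then $v_\ell(\mathbf NI)$ is even, and $\ell$ is inert in $F$ or in $F'$. In the first case $v_\ell(c_1)$ is even. In the second, $v_\ell(c_2)$ is even and $\ell\nmid a'$. Then $\ell\nmid c$, and again $v_\ell(c_1)$ is even.

(ii) $\ell$ splits completely in $L$, so $\ell\nmid c$. Let $\tau$ generate $\mathrm{Gal}(L/F')$. Modulo 2,
$$v_\ell(\mathbf NI)\equiv v_{\mathfrak L}(I-\sigma I)+v_{\tau\mathfrak L}(I-\sigma I)\equiv v_{\mathfrak L}(t\cdot\tau t)=v_{\mathfrak L}(c_1t_2^2)\equiv v_\ell(c_1).$$

(iii) $\ell\mid D$ and $\mathfrak L$ has residue degree 1. The primes over $\ell$ are $\mathfrak L$ and $\sigma\mathfrak L$, so
$$v_\ell(\mathbf NI)\equiv v_{\mathfrak L}(I-\sigma I)=v_\ell(c)-v_{\mathfrak L}(t_1)-v_{\mathfrak L}(t_2).$$
If $\ell\mid a$, then $v_\ell(c)=0$, $v_{\mathfrak L}(t_1)=v_\ell(c_1)$, and $v_{\mathfrak L}(t_2)$ is even. If $\ell\mid a'$, then $v_{\mathfrak L}(t_1)$ is even and $v_{\mathfrak L}(t_2)=v_\ell(c_2)$. Both cases give the claim.

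*Step 3: evaluation.* By Step 2, the divisor $N_{L/K}I+\mathfrak c$ has absolute norm $|c_2|$ modulo squares. The classical formula for genus characters is $x_b(\mathfrak d)=\sum_{\ell\mid b}(D,\mathbf N\mathfrak d)_\ell$. Also $\sum_{\ell\mid b}(D,-1)_\ell=0$, because $b$ is positive and $1\bmod4$. So (AC3) gives
$$\langle x_ax_b,c\rangle=\sum_{\ell\mid b}(D,c_2)_\ell.$$
Since $(a',c_2)_\ell=(a,c_1)_\ell=0$, we have $(D,c_2)_\ell=(a,c)_\ell$. ∎

We need two special cases, for $c$ a squarefree divisor of $D$:
$$\langle x_ax_b,c\rangle=\sum_{\ell\mid\gcd(a,b)}[c/\ell]\qquad\text{if }\gcd(c,ab)=1,\tag2$$
$$\langle x_ax_b,c\rangle=\sum_{\ell\mid a}v_\ell(c)[b/\ell]+\sum_{\ell\mid b}v_\ell(c)[a/\ell]\qquad\text{if }\gcd(a,b)=1.\tag3$$
For (3), it suffices to treat $c=-1$ and $c$ prime, exchanging $a$ and $b$ when $c$ is a prime factor of $a$.

## 4. Proof of Theorem B

Let $T$ be the set of primes $\equiv3\pmod4$ that divide $D$. We apply Lemma 1 to
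$$P=\{x_{qq'}:q,q'\in T,\ q\ne q'\}.$$
Fix $a=qq'$ and $x=x_a$. Put
$$U=\{r\in T\setminus\{q,q'\}:[q/r]=[q'/r]=0\}=\{r_0,\dots,r_m\}.$$
Applying (E) with both signs at a third prime shows that $m\ge1$. In the same way there are distinct $w,w'\in T$ modulo which both $q$ and $q'$ are nonresidues.

**Condition (K1).** Choose $s_1,s_2\in T$ so that $([q/s_i],[q'/s_i])$ equals $(0,1)$ and $(1,0)$ respectively. By (AC2) and (2), the matrix $(x\,x_{r_0s_i}x_{r_0s_j})_{i,j}$ is the $2\times2$ identity matrix.

**Condition (K2).** Put
$$y_j=x_{r_0r_j}\quad(1\le j\le m),\qquad y_{m+1}=x_{ww'}.$$
For distinct $r,r'\in T$ and an odd prime $s\nmid rr'$, quadratic reciprocity gives $[rr'/s]=[s/r]+[s/r']$. Hence (3) gives $xy_j=0$ for all $j$.

Let $W\subset V$ be the annihilator of $\sum_{j\le m}y_jA_1$.

*Claim: $W\subset\langle q,q'\rangle$.*

Represent an element of $W$ by a squarefree divisor $c$ of $D$, and put $c_\ell=v_\ell(c)\in\mathbb F_2$. For distinct $r,r'\in U$, the class $x_{rr'}$ lies in the span of $y_1,\dots,y_m$. So (3) gives, for every $b\in\mathcal D$ prime to $rr'$,
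$$c_r[b/r]+c_{r'}[b/r']+\sum_{\ell\mid b}c_\ell[rr'/\ell]=0.\tag4$$
Say that an odd prime $s\mid D$ *separates* $r,r'$ if $s\nmid rr'$ and $[rr'/s]=1$.

- Suppose $s\equiv1\pmod4$ separates $r,r'$. Then (4) with $b=s$ gives $c_s\in\{c_r,c_{r'}\}$.
- Suppose $s\in T$ separates $r,r'$. For each $e\in\mathbb F_2$, (E) and reciprocity give $s'\in T$ with $[s'/r]=[s'/r']=e$. Taking $b=ss'$ in (4), for both values of $e$, gives $c_s=c_r=c_{r'}$.

By (E), every pair in $U$ is separated by some $s\in T$. So $c_\ell$ is constant on $U$. Every odd prime $s\mid D$ outside $U\cup\{q,q'\}$ separates some pair in $U$, by (E) applied to $q,q',s$. So $c_\ell$ is constant on all odd primes $\ell\mid D$ other than $q,q'$.

After multiplying by $D$ modulo squares if necessary, we may assume that $c\mid 2qq'$, with $c$ odd if $D$ is odd. For distinct $r,r'\in U$, formula (2) now gives
$$0=\langle x_{rr'}x_{rw},c\rangle=[c/r].$$
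On $U$ we have $[-1/r]=1$ and $[q/r]=[q'/r]=0$. If $D$ is even, then $[2/r]$ takes both values on $U$, by (E). Hence $c\in\langle q,q'\rangle$, which proves the claim.

Consider now the annihilator of $\sum_{j\le m+1}y_jA_1$. It lies in $\langle q,q'\rangle$. It contains $a$, because $xy_j=0$. It does not contain $q$, because $\langle y_{m+1}x_{wr_0},q\rangle=[q/w]=1$. So it equals $\langle a\rangle$, and (AC2) gives $\sum_{j\le m+1}y_jA_1=x^\perp$.

It remains to check the last part of (K2). For $2\le j\le m$, use (E) to choose $s,s'\in T\setminus\{r_0,r_1,r_j\}$ with $[r_0/s]\ne[r_0/s']$. By (2),
$$y_1y_jx_{ss'}=[ss'/r_0]=1.$$
For $j=m+1$, note that $ww'\notin\langle q,q'\rangle$ in $V$, since $D$ has the further odd prime factor $r_0$. Thus $ww'\notin W$. By (AC2), $y_{m+1}y_iA_1\neq0$ for some $i\le m$.

Lemma 1 now shows that $A$ is generated in degree 1 and is Koszul. In particular, it is quadratic.

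**From the ring to the group.** We use the following result [PV, §3.2, Theorem and its proof].

> Let $G$ be a finitely generated pro-$p$ group and $H=H^*(G)$. Let $\mathrm qH$ be the quadratic algebra defined by the product $H^1\otimes H^1\to H^2$. Suppose that $\mathrm qH$ is Koszul, and that $\mathrm qH\to H$ is surjective in degree 2 and injective in degree 3. Then $\mathrm qH\cong H$. Moreover, the algebra $\operatorname{gr}\mathbb F_p[[G]]$, graded by powers of the augmentation ideal, is Koszul with cohomology $H$.

Take $G=G_K$. Since $A$ is generated in degree 1, the map $\kappa$ is bijective in degrees $\le2$. Hence the composite $\mathrm qH\to H\to A$ is an isomorphism, and all the hypotheses hold. Therefore $\kappa$ is an isomorphism.

By (1), $H^3(G_K)\ne0$ and $H^4(G_K)=0$, so $\operatorname{cd}G_K=3$. By Koszul duality, $\operatorname{gr}\mathbb F_2[[G_K]]$ has Hilbert series $1/(1-dt+(d+\nu)t^2-t^3)$. By Jennings' theorem [DDMS, Ch. 12], this series equals $\prod_n(1+t^n)^{a_n}$. ∎

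## 5. Proof of Theorem C

In this section $p$ is odd. Write $Y_E=\operatorname{Spec}\mathcal O_E$ for any algebraic extension $E/\mathbb Q$. By [S, Prop. 2.1], $K$ is aspherical if and only if $H^i(Y_{K^\infty})=0$ for all $i\ge1$. In particular, asphericity depends only on $K^\infty$.

### 5.1. Going up

The following lemma is an analogue for branched covers of Schmidt's theorem on removing further primes [S, Thm. 4].

**Lemma 3.** *Let $K$ be totally real and aspherical, and let $K'/K$ be a finite Galois $p$-extension. Suppose every prime of $K$ that ramifies in $K'$ has infinite decomposition group in $G_K$. Then $K'$ is aspherical.*

*Proof.* Put $M=K^\infty$ and $M'=K'^\infty$. Let $Z\subset Y_K$ be the set of ramified primes and $j$ the inclusion of its complement. We use the same letter $j$ after base change.

The residue fields of $M$ over $Z$ have no extensions of degree $p$, so $H^1(Z_M)=0$. The exact sequence
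$$H^1(Z_M)\to H^2(Y_M,j_!\mathbb F_p)\to H^2(Y_M)$$
gives $H^2(Y_M,j_!\mathbb F_p)=0$.

The extension $M'/K$ is Galois, pro-$p$ and unramified outside $Z$, and it contains $M$. Let $E/K$ be a finite Galois subextension, with projection $\pi:Y_E\to Y_K$. Then $\pi_*j_!\mathbb F_p=j_!\mathcal L$, where $\mathcal L$ corresponds to the regular representation of the $p$-group $\mathrm{Gal}(E/K)$. So $j_!\mathcal L$ is an iterated extension of copies of $j_!\mathbb F_p$. Since $\pi$ is finite,
$$H^2(Y_E\times_{Y_K}Y_M,\ j_!\mathbb F_p)=H^2(Y_M,j_!\mathcal L)=0.$$

As $M/K$ is unramified, this fibre product is a finite disjoint union of copies of $Y_{EM}$. Also $H^2(Z_{EM})=0$, since finite fields have cohomological dimension 1. Hence $H^2(Y_{EM})=0$. Passing to the limit over $E$ gives $H^2(Y_{M'})=0$.

Finally, $H^1(Y_{M'})=0$ by maximality. The groups in degrees $\ge3$ vanish at every finite level, by (1), because all these fields are totally real. ∎

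### 5.2. The case of a core

We compare an upper bound for a Hilbert series with a Golod–Shafarevich lower bound, as in [An, L]. The argument is adapted here to a group generated by elements of order $p$.

**Proposition 4.** *If $K/\mathbb Q$ is cyclic of degree $p$ and its set $S$ of ramified primes is a core, then $K$ is aspherical.*

*Proof.* Koch's theorem [K, §11.4] presents the Galois group of the maximal pro-$p$ extension of $\mathbb Q$ unramified outside $S$. The generators are inertia generators $x_q$, for $q\in S$. The relations are $y_qx_qy_q^{-1}=x_q^q$. Modulo the Frattini subgroup, $y_q\equiv\prod_{r\ne q}x_r^{\ell_{qr}}$, where $\ell_{qr}\in\mathbb F_p$ is nonzero exactly when $q\to r$.

The field $K^\infty$ is the largest Galois subextension whose inertia groups have order at most $p$. Hence
$$\Gamma:=\mathrm{Gal}(K^\infty/\mathbb Q)=\langle x_q\ (q\in S)\mid x_q^p,\ [x_q,y_q]\rangle .$$
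Let $\Lambda=\mathbb F_p[[\Gamma]]$, with augmentation ideal $\mathfrak m$. Put $\xi_q=x_q-1$, so that $\xi_q^p=0$. Let $R(t)$ be the Hilbert series of $\operatorname{gr}\Lambda$, and put
$$\gamma=\frac{1-t^{p-1}}{1-t^p},\qquad \Phi=1-8t\gamma+8t^2\gamma .$$

*Step 1: $R\le1/\Phi$ coefficientwise.* The algebra $\operatorname{gr}\Lambda$ is generated by eight letters, the classes of the $\xi_q$. Each letter has $p$-th power zero. Each commutes with a linear combination, with nonzero coefficients, of the two letters to which it points.

Call the letters of $Q_0\cup Q_2$ *upper* and the others *lower*. Order the letters so that upper letters exceed lower ones. Order words by length, and then lexicographically.

If an upper letter $a$ points to $b>b'$, its relation is
$$a(\beta b+\beta'b')-(\beta b+\beta'b')a,\qquad \beta\beta'\ne0.$$
The leading word is $ab$. Multiplying on the right by $b^{p-1}$ and using $b^p=0$ gives a relation with leading word $ab'b^{p-1}$. Similarly, if a lower letter $b$ points to $a>a'$, we obtain the leading words $ab$ and $a^{p-1}a'b$. So $\operatorname{gr}\Lambda$ is spanned by the words that avoid these sixteen subwords and all $p$-th powers of letters. We count these words.

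Call a word *reduced* if it contains no $p$-th power of a letter. Let $B$ be the generating series of reduced words in four letters, including the empty word. The series $B_0$ of those beginning with a given letter satisfies $B_0=(t+\dots+t^{p-1})(B-B_0)$. Hence $B_0=t\gamma B$ and $B=1/(1-4t\gamma)$. The reduced words beginning with $b$ or with $b'b^{p-1}$ have series
$$t\gamma B+t^p(1-t\gamma)B=tB.$$
The same counts apply to endings.

Consider pairs consisting of a nonempty reduced upper word followed by a nonempty reduced lower word. Each of the eight letters forbids a set of such pairs with series $t\gamma B\cdot tB$. These eight sets are disjoint, because the two letters at the junction determine the arrow and hence its source. So the allowed pairs have series $C=(B-1)^2-8t^2\gamma B^2$.

An allowed word consists, uniquely, of a reduced lower word, a sequence of allowed pairs, and a reduced upper word. Each of these three parts may be empty. The total series is $B^2/(1-C)=1/\Phi$.

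*Step 2: a partial resolution.* Put $M=\bigoplus_q(\Lambda/\Lambda\xi_q^{p-1})e_q$. Let $\partial$ be the Fox derivative, so $\partial x_q=e_q$ and $\partial(uv)=\partial u+u\,\partial v$.

The kernel of $\bigoplus_q\Lambda e_q\to\Lambda$, $e_q\mapsto\xi_q$, is generated by the derivatives of the relators [NSW, Ch. V, §6]. These are $\xi_q^{p-1}e_q$ and, up to a unit,
$$\rho_q=\xi_q\,\partial y_q-(y_q-1)e_q.$$
Since $x_q$ and $y_q$ commute in $\Gamma$, we have $\xi_q^{p-1}\rho_q=0$ in $M$. We obtain an exact sequence
$$M\xrightarrow{\ e_q\mapsto\rho_q\ }M\xrightarrow{\ e_q\mapsto\xi_q\ }\Lambda\to\mathbb F_p\to0.\tag5$$

*Step 3: the first map in (5) is injective.* We have $\rho_q\in\mathfrak mM$, and the second map sends $\mathfrak m^NM$ onto $\mathfrak m^{N+1}$. So for $N\ge0$ the sequence
$$M/\mathfrak m^{N-1}M\to M/\mathfrak m^NM\to\Lambda/\mathfrak m^{N+1}\to\mathbb F_p\to0$$
is exact, where $\mathfrak m^i=\Lambda$ for $i\le0$. Let $k_N$ be the dimension of the kernel of its first map.

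The element $x_q$ lies outside the Frattini subgroup of $\Gamma$. By Jennings' theorem, $\Lambda$ therefore has a topological monomial basis, compatible with the $\mathfrak m$-adic filtration, in which the last factor is $\xi_q^j$ with $0\le j<p$. The monomials with $j=p-1$ span $\Lambda\xi_q^{p-1}$ topologically. Hence $\operatorname{gr}M$ has Hilbert series $8\gamma R$. Counting dimensions gives
$$\Phi R=1+(1-t)\sum_Nk_Nt^N.$$
If some $k_N$ were positive, the first nonzero coefficient of $R-1/\Phi$ would be positive. This contradicts Step 1. So every $k_N$ is zero, and the first map in (5) is injective.

*Step 4: restriction to $G_K$.* The subgroup $G_K$ is normal of index $p$ in $\Gamma$ and contains no $x_q$. Thus $\Lambda=\bigoplus_{j<p}\mathbb F_p[[G_K]]\xi_q^j$ for each $q$. So (5) is a free resolution over $\mathbb F_p[[G_K]]$ of length 2, with ranks $8(p-1)$, $8(p-1)$ and $p$.

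Hence $\operatorname{cd}G_K\le2$, and $G_K$ has Euler characteristic $p$. This gives $h^2(G_K)=d+p-1$, which equals $h^2(\mathcal O_K)$ by (1). Therefore $\kappa$ is an isomorphism. ∎

### 5.3. Adding the other primes

For a prime $r\equiv1\pmod p$ or $r=p$, let $\chi_r$ be a nonzero $\mathbb F_p$-valued character of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ ramified only at $r$. For a finite set $S$ of such primes, let $E_S$ be the field cut out by all the $\chi_r$ with $r\in S$.

The cyclic fields of degree $p$ with ramification set $S$ correspond to the characters $\sum_{r\in S}c_r\chi_r$ with all $c_r\neq0$. The field $E_S$ is unramified over each of them. So any one of them is aspherical if and only if $E_S$ is.

Suppose $E_S$ is aspherical, and let $q\notin S$ be the next prime in the given order. Then $\chi_r(\mathrm{Frob}_q)\ne0$ for at least two $r\in S$. Since $p\ge3$, we can choose all $c_r\ne0$ so that $\sum_rc_r\chi_r(\mathrm{Frob}_q)=0$. Let $K_0$ be the corresponding field.

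Every Frobenius element at $q$ in $\mathrm{Gal}(K_0^\infty/\mathbb Q)$ is then a nontrivial element of $G_{K_0}$. This group has finite cohomological dimension, so the element has infinite order. The extension $E_{S\cup\{q\}}/K_0$ is unramified outside $q$. By Lemma 3, $E_{S\cup\{q\}}$ is aspherical.

Induction from Proposition 4 shows that $K$ is aspherical. By (1), $\operatorname{cd}G_K=2$. ∎

## 6. Proof of Theorem A

For $p=2$ put $g=1$. For odd $p$, let $g$ be the multiplicative function with $g(p^2)=p-1$, with $g(\ell)=p-1$ for primes $\ell\equiv1\pmod p$, and with $g=0$ on all other prime powers. In both cases $\sum_{\ell\le x}g(\ell)/\ell=\log\log x+O(1)$.

A nonnegative multiplicative function $F$ that is bounded on prime powers satisfies
$$\sum_{n\le x}F(n)\ll\frac{x}{\log x}\exp\Big(\sum_{\ell\le x}\frac{F(\ell)}\ell\Big)\qquad(x\ge2),$$
with a constant depending only on the bound [HR].

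Let $\mathcal R$ be any set of primes on which $g\neq0$, and let $\omega_{\mathcal R}(n)$ count the distinct prime factors of $n$ in $\mathcal R$. Taking $F=g\cdot2^{-\omega_{\mathcal R}}$ gives, uniformly in $\mathcal R$,
$$\sum_{n\le x,\ \omega_{\mathcal R}(n)\le3}g(n)\ \ll_p\ x\exp\Big(-\frac12\sum_{r\in\mathcal R,\ r\le x}\frac1r\Big).\tag6$$

### 6.1. The case $p=2$

There are $\gg X$ quadratic discriminants of each sign with $|D|\le X$. By Theorem B, it suffices to show that only $o(X)$ of them fail (E).

Put $\lambda=\log\log X$, $y=\exp((\log X)^{1/4})$ and $z=\exp((\log X)^{1/2})$. For a squarefree integer $m\ne1$, of either sign, define the sum over primes
$$S(m)=\sum_{y<r\le z}\frac1r\Big(\frac mr\Big).$$
Call $m$ *bad* if $|S(m)|>1$. By the Siegel–Walfisz theorem, no $m$ with $|m|\le(\log X)^{100}$ is bad once $X$ is large.

For larger $m$ we use the bilinear estimate of [HB, Lemma 4]. For coefficients of modulus at most 1 supported on odd squarefree integers,
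$$\sum_{M<m\le2M}\ \sum_{N<n\le 2N}\alpha_m\beta_n\Big(\frac mn\Big)\ll MN\min(M,N)^{-1/32}.$$
Absorb the sign of $m$, and a possible factor 2, into $\beta_n$. Dyadic decomposition then gives
$$\sum_{(\log X)^{100}<|m|\le X}\frac{|S(m)|}{|m|}\ll(\log X)^{2-100/32}=o(1).$$
So only $o(X)$ discriminants have a bad divisor. By (6), only $o(X)$ have at most three prime factors greater than $z$. Discard both sets.

Suppose a remaining $D$ fails (E) for the primes $\ell_1,\ell_2,\ell_3$ and signs $e_i$. Then $X/(\ell_1\ell_2\ell_3)>z$, and $D$ has no prime factor in
$$\mathcal R=\{r\in(y,z]:r\equiv3\ (\mathrm{mod}\ 4),\ (\tfrac{\ell_i}r)=e_i\text{ for }i=1,2,3\}.$$
Away from the $\ell_i$, the indicator function of $\mathcal R$ on the primes in $(y,z]$ is
$$\tfrac1{16}\big(1-(\tfrac{-1}r)\big)\prod_i\big(1+e_i(\tfrac{\ell_i}r)\big).$$
No divisor of $\ell_1\ell_2\ell_3$ is bad, so $\sum_{r\in\mathcal R}1/r=\lambda/64+O(1)$.

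Apply (6) to $|D|/(\ell_1\ell_2\ell_3)$, and sum over the triples and signs. The number of remaining failures is $O(X\lambda^3e^{-\lambda/128})=o(X)$. ∎

### 6.2. The case of odd $p$

There are $g(f)/(p-1)$ cyclic fields of degree $p$ and conductor $f>1$, each of discriminant $f^{p-1}$. Moreover $\sum_{f\le X}g(f)\sim c_pX$ with $c_p>0$ (see [W]). We count conductors with weight $g$, and verify the hypothesis of Theorem C outside a set of density zero.

Consider the primes $r\equiv1\pmod p$. Finitely many conditions of the form $r\to q$ (for primes $q\equiv1\bmod p$) and $q'\to r$ (for any primes $q'$) can be independently prescribed to hold or fail, on a set of $r$ of positive density. This follows from Chebotarev's theorem, as in [L]. Indeed, over $\mathbb Q(\zeta_p)$ the extensions defined by the $\chi_q$ and by the $\sqrt[p]{q'}$ are linearly disjoint. The former are abelian over $\mathbb Q$, and no nontrivial subextension of the compositum of the latter is.

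*Step 1: for every $\varepsilon>0$ there are finitely many cores such that the conductors containing none of them have upper density less than $\varepsilon$.*

Choose the eight primes successively. Given a partial core, the primes that extend it have positive density, so their reciprocal sum diverges. By (6), the conductors with no such prime factor below $z$ have arbitrarily small upper density when $z$ is large. At each of the eight stages there are only finitely many partial cores to consider. This proves Step 1.

Now fix a core and two of its primes $q_1,q_2$. Put
$$\mathcal R=\{r\equiv1\ (\mathrm{mod}\ p):r\to q_1,\ r\to q_2\},\qquad\mathcal R_q=\{r\in\mathcal R:q\to r\}.$$
The set $\mathcal R$ consists of the primes in certain residue classes, and has density $\alpha>0$. Each $\mathcal R_q$ also has positive density.

Suppose $f$ contains the core, and $\omega_{\mathcal R_q}(f)\ge2$ for every prime $q\mid f$. Then Theorem C applies: list the core first, then the other prime factors in $\mathcal R$, and then the rest. It remains to show that the second condition fails only on a set of density zero.

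*Step 2: if $\sigma(q)=\sum_{r\in\mathcal R_q,\,r\le q}1/r$, then*
$$\sum_q q^{-1}e^{-\sigma(q)/2}<\infty.\tag7$$

Let $N=2^k$. Let $I_r(n)$ be 1 if $n$ is not a $p$-th power modulo $r$, and 0 otherwise. Its mean over a period is $(1-1/p)(1-1/r)\ge\frac12$. Put
$$s(n)=\sum_{r\in\mathcal R,\ k^2<r\le N^{1/4}}\frac{I_r(n)}r.$$
For large $k$, the mean $\mu$ of $s$ over a period is at least $\frac\alpha3\log k$. By the Chinese remainder theorem, $I_r$ and $I_{r'}$ are independent modulo $rr'$ when $r\ne r'$. Hence
$$\sum_{N<n\le2N}(s(n)-\mu)^2\ll N\sum_{r>k^2}r^{-2}+N^{1/2}\ll N/k^2.$$
So all but $O(N/k^2)$ primes $q\in(N,2N]$ satisfy $\sigma(q)\ge s(q)\ge\mu-1$. This interval therefore contributes $O(k^{-2}+k^{-1-\alpha/6})$ to (7). Summing over $k$ proves (7).

*Step 3: summation over $q$.* Let $N_q(X)$ be the weighted number of $f\le X$ with $q\mid f$ and $\omega_{\mathcal R_q}(f)\le1$. By (6),
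$$\frac{N_q(X)}X\ll\frac1q\exp\Big(-\frac12\sum_{r\in\mathcal R_q,\ r\le X/q}\frac1r\Big).$$
For fixed $q$, this tends to zero as $X\to\infty$.

Fix $0<\eta<\frac12$. For $q\le X^{1-\eta}$ we have $\sum_{X/q<r\le q}1/r=O_\eta(1)$. Hence $N_q(X)/X\ll_\eta q^{-1}e^{-\sigma(q)/2}$. By (7) and dominated convergence,
$$\sum_{q\le X^{1-\eta}}N_q(X)=o(X).$$
The conductors with a prime factor greater than $X^{1-\eta}$ have total weight
$$\ll\frac X{\log X}\sum_{m\le X^\eta}\frac{g(m)}m\ll\eta X+\frac X{\log X}.$$
Let $X\to\infty$ and then $\eta\to0$. The second condition thus fails only on a set of density zero. Together with Step 1, this proves Theorem A. ∎

**Remark.** The criteria in Theorems B and C require many ramified primes, and we do not claim that they are necessary. For odd $p$, we do not decide whether some $G_K$ has finite cohomological dimension greater than 2.
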